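# Cycle-free models for oriented theories and for motives at the characteristic

Claude

*Autonomous unpublished manuscript*

**Abstract.** Bachmann and Hopkins proved that over a field of characteristic $p$ the space $K(\mathbb Z_{(p)}(n),2n)$ is the $n$-th normed power of $K(\mathbb Z_{(p)}(1),2)$. We extend their theorem in two directions. First, we replace normed powers by explicit sheaves of commutative rings, and obtain models in all weights for the theory attached to any $p$-local formal group law, including $K$-theory and cobordism. Second, we extend the model from Tate motives to the motives of all smooth schemes. For this we prove that Voevodsky's motives are the $H\mathbb Z$-modules over every field, without inverting the characteristic.

## 1. Introduction

Let $k$ be a field of characteristic $p$, let $\Lambda=\mathbb Z_{(p)}$, and let $\mathbb L$ be the $p$-local Lazard ring. Let $\mathrm{Sm}$ be the category of smooth quasi-projective $k$-schemes. Write $L$ for the localization from presheaves of spectra on $\mathrm{Sm}$ to the category $SH^{S^1}(k)$ of $\mathbb A^1$-invariant Nisnevich sheaves. Connectivity refers to homotopy sheaves.

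We use the adjunction $\sigma^\infty:SH^{S^1}(k)\rightleftarrows SH(k):\omega^\infty$, the effective covers $f_j$ and the slices $s_j$. The object $\Lambda(n)[2n]=\omega^\infty\Sigma^{2n,n}H\Lambda$ is $n$-connective.

### 1.1 Previous results

The main theorem of Bachmann and Hopkins is the following.

> **(BH1)** [BH, Theorem 1.6] For $n\ge1$, the canonical multiplicative maps $D_n^\otimes K(\Lambda(1),2)\to K(\Lambda(n),2n)$ are equivalences of normed monoids.

They deduce:

> **(BH2)** [BH, Theorems 7.2, 7.3, 7.6 and the proof of 7.5] We have $H\mathbb Z\simeq MGL/(t_1,t_2,\dots)$, so $H\mathbb Z$ is cellular. Moreover $s_jMGL_{(p)}\simeq\Sigma^{2j,j}H\Lambda\otimes\mathbb L_j$, the spectrum $f_jMGL$ is $j$-connective, and $\pi_{2*,*}MGL_{(p)}=\mathbb L$.

They also compute the homology of the infinite loop spaces of $MGL$, describe the spectrum $MGL_{(p)}$ by norms, and predict further descriptions of this kind [BH, Remark 1.7]. Earlier, Bachmann showed that $SH(k)_{(p)}$ is $\mathbb Z$-linear [Ba1].

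For $K$-theory, it is known that $KGL$ is obtained from $\Sigma^\infty_+\mathbb P^\infty$ by inverting the Bott class [GS, SØ]. There is also a Segal–Becker splitting [JP].

The equivalence $\mathrm{Mod}_{H\mathbb Z}\simeq DM(k)$ is known in characteristic zero [RØ], and after inverting $p$ [HKØ, CD2]. Zhang [Z] recently treated noetherian bases, using a reconstruction theorem of Cisinski and Déglise, again with the residue characteristics inverted.

### 1.2 New results

View $\mathbb P^\infty$ as the sheaf of polynomials $f\in\mathcal O[t]$ whose coefficients generate the unit ideal, modulo $\mathcal O^\times$. Multiplication of polynomials makes it a commutative monoid, pointed by $1$.

**Convention.** Algebraic constructions on étale sheaves are performed sectionwise and then étale-sheafified. Examples are $\mathrm{Sym}^n$, the free module $\Lambda[Y]$ and the quotient $Y/G$. When we apply $L$ to an étale sheaf of abelian groups, we regard it only as a presheaf of Eilenberg–Mac Lane spectra. No étale cohomology is taken.

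Put $D=(\mathbb P^\infty)^{gp}\otimes\Lambda$. Let $R=\bigoplus_{i\in\mathbb Z}R^i$ be a commutative graded $\Lambda$-algebra with a formal group law $F=\sum a_{ij}x^iy^j$, where $a_{ij}\in R^{1-i-j}$. For $m\ge0$ define an étale sheaf of graded rings
$$\mathcal A_m=R[x_f: f\in\mathbb P^\infty]\big/\big((x)^m,\ x_1,\ x_{fg}-F(x_f,x_g)\big),\qquad \deg x_f=1.$$
Here $(x)$ is the ideal generated by all the $x_f$. This is a truncated formal group algebra in the sense of [CPZ]. Write $\mathcal A_m^n$ for its part of degree $n$.

Let $E_R=MGL_{(p)}\otimes_{\mathbb L}R$, as defined in §3. Examples are $H\Lambda$, $MGL_{(p)}$, $BP$, $KGL_{(p)}$ and the Morava $K$-theories. We impose no flatness or finiteness condition on $R$.

**Theorem A.** *For every $(R,F)$, every $n\in\mathbb Z$ and every $m\ge0$, there are equivalences*
$$L\mathcal A_m^n\simeq\omega^\infty\Sigma^{2n,n}(E_R/f_{m-n}E_R),\qquad \lim_m L\mathcal A_m^n\simeq\omega^\infty\Sigma^{2n,n}E_R.$$
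*The latter are compatible with products and send $x_f$ to $c_1(f^*\mathcal O(1))$.*

For the additive law over $\Lambda$, this reads $L\,\mathrm{Sym}^nD\simeq\Lambda(n)[2n]$. Proposition 2.6 identifies the left side with the normed power, so this special case is (BH1). Proposition 2.5 also settles the case $n=0$, which (BH1) excludes, after group completion and $p$-localization.

For $K$-theory the inverse limit is unnecessary.

**Theorem B.** *There is an equivalence of sheaves of $E_\infty$-rings $L\Lambda[\mathbb P^\infty]\simeq K_{(p)}$. It identifies the powers of the augmentation ideal $J\subset\Lambda[\mathbb P^\infty]$ with the motivic filtration: $LJ^m\simeq\omega^\infty f_mKGL_{(p)}$.*

The analogue at a prime $\ell\ne p$ is false, since $K(\overline{\mathbb F}_p)^\wedge_\ell\simeq ku^\wedge_\ell$ is not a $\mathbb Z$-module.

**Theorem C.**

1. *Over every field, $\mathrm{Mod}_{H\mathbb Z}(SH(k))\to DM(k,\mathbb Z)$ is an equivalence.*
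2. *For every $X\in\mathrm{Sm}$ and $n\in\mathbb Z$,*
$$\mathrm{map}_{DM}\big(M(-),\,M(X)(n)[2n]\otimes\Lambda\big)\simeq\operatorname*{colim}_r\ \Omega^r_{\mathbb P^1}L\big(X_+\wedge\mathrm{Sym}^{n+r}D\big).$$

For $X=\operatorname{Spec}k$ the system is constant and we recover the model above.

We do not reprove (BH1) or (BH2), which we quote from a preprint. Theorems A, B and C(2) depend on them. Theorem C(1), and §2 up to Proposition 2.6, do not.

### 1.3 Preliminaries

**Reduction to $\mathbb F_p$.** The field $k$ is a filtered union of smooth $\mathbb F_p$-algebras, so pullback of presheaves to $k$ is computed by filtered colimits of sections. It preserves the explicit sheaves above, preserves connectivity, and commutes with $L$, $\omega^\infty$ and $f_j$ (see [Ho, Appendix A]). It also commutes with the limit in Theorem A, because $f_jE_R$ is $j$-connective (§3). **In §§2–4 we therefore take $k=\mathbb F_p$.**

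**Morel's theorems** [Mo1, Mo2]. The functor $L$ preserves connectivity. A homotopy sheaf $\mathcal G$ of an object of $SH^{S^1}(\mathbb F_p)$ is strictly $\mathbb A^1$-invariant. It is therefore unramified: for connected $U$,
$$\mathcal G(U)=\bigcap_{u\in U^{(1)}}\mathcal G(\mathcal O_{U,u})\subset\mathcal G(k(U)).$$
Every pointed map $\mathbb G_m\to\mathcal G$ extends to a homomorphism $K_1^{MW}\to\mathcal G$ [Mo2, Theorem 3.37].

**Stalks.** Let $\mathcal O^h\subset\mathcal O^{sh}$ be the henselization and a strict henselization at a point of a smooth scheme, with Galois group $\Gamma$. For an étale sheaf $Y$ we have $Y(\mathcal O^h)=Y(\mathcal O^{sh})^\Gamma$. Constructions that preserve filtered colimits commute with taking strict stalks $Y(\mathcal O^{sh})$. This gives the following principle.

> **(S)** A short exact sequence that splits $\Gamma$-equivariantly on all strict stalks is Nisnevich exact. An augmentation $Y_\bullet\to Y$ that is a $\Gamma$-equivariant simplicial homotopy equivalence on all strict stalks is a Nisnevich-local equivalence, and remains so after applying any construction that preserves filtered colimits.

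**Lemma 1.1.** *The strict stalks of $\mathbb P^\infty$ are free commutative monoids.*

*Proof.* Let $(\mathcal O,\mathfrak m)$ be a regular local ring. Then $\mathcal O[t]$ is factorial with unit group $\mathcal O^\times$, and $\mathfrak m[t]$ is a prime ideal. So $\mathbb P^\infty(\mathcal O)=(\mathcal O[t]\setminus\mathfrak m[t])/\mathcal O^\times$ is free on the classes of the prime elements outside $\mathfrak m[t]$. ∎

The basis of a free commutative monoid is unique, so $\Gamma$ permutes it.

## 2. Normed powers are symmetric powers

### 2.1 Setup

Let $\mathcal K$ be the $(2,1)$-category of spans $X\leftarrow V\to Y$ in $\mathrm{Sm}$ whose left leg is finite étale. Put $\mathcal M=\mathcal P_\Sigma(\mathcal K)$. Its motivic localization is the category of normed monoids of [BH].

The forgetful functor $\mathcal M\to\mathcal P_\Sigma(\mathrm{Sm})$ is conservative and preserves sifted colimits. Call its left adjoint $T$. Then $T\mathcal X(U)$ is the space of finite étale maps $V\to U$ together with a point of $\mathcal X(V)$. Every $M\in\mathcal M$ is the realization of $T^{\bullet+1}M$.

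The category $\mathcal M$ is normed, and $T$ and motivic localization are normed functors ([Ba2, §3.3], [BH, §§3.1, 4.1]). We use only the following consequences. The functors $D_n^\otimes$ on $\mathcal M$ preserve sifted colimits. They form a graded commutative semiring $D^\otimes_\bullet M$, compatibly with motivic localization. For an étale stack $\mathcal X$,
$$T\mathcal X=\coprod_{d\ge0}[\mathcal X^d/\Sigma_d],\qquad D_n^\otimes T\mathcal X=T[\mathcal X^n/\Sigma_n].\tag{2.1}$$
Here brackets denote étale quotient stacks, and products are given by concatenation.

An étale sheaf of commutative monoids defines an object of $\mathcal M$, with transfers given by étale-local summation. This functor has a left adjoint $\pi$, given by the étale sheaf of connected components. One checks this on representables and extends by sifted colimits. We have $\pi T=N\pi$, where $N$ is the free commutative monoid functor.

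Let $\mathcal N$ be the category of additive presheaves of spectra on $\mathcal K$ whose restriction to $\mathrm{Sm}$ is a $p$-local object of $SH^{S^1}(k)$. Let $\mathrm{St}:\mathcal M\to\mathcal N$ be left adjoint to $\Omega^\infty$.

**Lemma 2.1.** *The forgetful functor $\mathcal N\to SH^{S^1}(k)$ preserves colimits and sends $\mathrm{St}\,M$ to $L(M^{gp})_{(p)}$.*

*Proof.* On additive presheaves of spectra, forgetting transfers preserves colimits. So it suffices to show that it sends the generating motivic equivalences to motivic equivalences.

The map $T(\mathbb A^1\times X)^{gp}\to T(X)^{gp}$ is an $\mathbb A^1$-homotopy equivalence. If $X_\bullet\to X$ is the Čech nerve of a Nisnevich cover, then $|TX_\bullet|\to TX$ is an equivalence on stalks. Indeed, a finite scheme over a henselian local scheme is a sum of henselian local schemes. ∎

### 2.2 Removing finite stabilizers

The unit $\mathbf 1=\mathrm{St}\,T(\operatorname{Spec}k)$ for Day convolution is a sheaf of $E_\infty$-rings, and every $E\in\mathcal N$ is a module over it. A finite étale map $f:V\to U$ defines a class $[f]\in\pi_0\mathbf 1(U)$. The endomorphism $f_*f^*$ of $E(U)$ is multiplication by $[f]$.

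The next proof adapts Serre's splitting principle for étale algebras [GMS, §24].

**Lemma 2.2.** *If $f$ has constant degree prime to $p$, then $[f]$ is a unit.*

*Proof.* Let $\mathcal G$ be the zeroth homotopy sheaf of $\mathbf 1$, and put $\alpha(f)=[f]-\deg f\in\mathcal G(U)$. Being a unit is a local condition, so it suffices to prove $\alpha(f)=0$ for every finite étale $f$.

We induct on the degree $d$, the case $d\le1$ being clear. The invariant $\alpha$ commutes with base change and is additive in $V$. Since $\mathcal G$ is unramified, it suffices to treat separable field extensions of function fields.

*Case $d=2$, $p=2$.* The extension is pulled back from the Artin–Schreier cover of $\mathbb A^1$, which splits over $0$. So $\alpha=0$ by $\mathbb A^1$-invariance.

*Case $d=2$, $p$ odd.* The extension is pulled back from the cover $z^2=u$ of $\mathbb G_m$. The invariant of this cover is a pointed map $\phi:\mathbb G_m\to\mathcal G$ with $\phi(u^2)=0$. In $K_1^{MW}$ we have $[u^2]=(1+\langle-1\rangle)[u]$, and in $GW(\mathbb F_p)$ we have $2\langle-1\rangle=2$. Hence $4\phi(u)=2\phi(u^2)=0$. Since $\mathcal G$ is $p$-local, $\phi=0$.

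*Case $d\ge3$.* By the primitive element theorem, it suffices to treat the universal separable monic polynomial, over $\mathbb A^d\setminus\Delta$. The discriminant locus $\Delta$ is irreducible, being the image of $(a,h)\mapsto(t-a)^2h$. At its generic point $\eta$, the roots have multiplicities $2,1,\dots,1$. These are not all equal, so over $k(\eta)$ the polynomial has two coprime monic factors of positive degree. By Hensel's lemma it factors over $\mathcal O_\eta^h$.

By additivity and induction, $\alpha$ vanishes over the fraction field of $\mathcal O_\eta^h$. By Nisnevich descent it extends over $\eta$, and hence to $\mathbb A^d$. So it comes from $\mathcal G(k)$. It vanishes on the ordered configuration space, where the cover splits. That space is a nonempty open subset of an affine space, so $\mathcal G(k)$ injects into its sections. Thus $\alpha=0$. ∎

For $E\in\mathcal N$ and a stack $\mathcal X$, put
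$$E(\mathcal X)=\lim_{U\to\mathcal X}E(U)=\mathrm{map}(\mathrm{St}\,T\mathcal X,E).$$
Let $f:\mathcal Y\to\mathcal X$ be representable and finite étale. The limit of the transfers along the maps $U\times_{\mathcal X}\mathcal Y\to U$ is a transfer $f_*:E(\mathcal Y)\to E(\mathcal X)$, compatible with base change. If the degree is prime to $p$, then $f_*f^*$ is a limit of equivalences by Lemma 2.2. So $E(\mathcal X)$ is a retract of $E(\mathcal Y)$, naturally under base change.

The use of Artin–Schreier theory in the next lemma follows [Ba1].

**Lemma 2.3.** *Let $G\to W$ be a surjection of finite groups, and let $W$ act on an étale sheaf $Z$. Then $\mathrm{St}\,T$ inverts $q:[Z/G]\to[Z/W]$.*

*Proof.* Suppose first that $G$ is a $p$-group. We show that $q$ is a motivic equivalence. By induction we may assume the kernel is a central subgroup $C_p$. Colimits are universal, so we may check after pullback to an affine $U\to[Z/W]$.

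The pullback is a $C_p$-gerbe over $U$. Since $H^2_{\acute et}(U,\mathbb Z/p)=0$, it is $U\times B_{\acute et}C_p$. On affine schemes, $B_{\acute et}C_p$ is the quotient groupoid of $\mathbb G_a$ by the $\mathbb G_a$-action $a\cdot x=x+a^p-a$. This is the realization of a simplicial scheme consisting of affine spaces, so it is motivically contractible.

Now let $G$ be arbitrary and let $E\in\mathcal N$. The map $E(q)$ is a retract of the corresponding map for a Sylow $p$-subgroup of $W$ and its preimage in $G$. So we may assume $W$ is a $p$-group.

A Sylow $p$-subgroup $P\subset G$ then surjects onto $W$. Let $f:[Z/P]\to[Z/G]$ be the induced map. By the first part, $f^*q^*$ is an equivalence, so $f^*$ is split surjective. By the transfer, $f^*$ is split injective. Hence $f^*$ and $q^*$ are equivalences. ∎

**Lemma 2.4.** *Let a finite group $G$ act on an étale sheaf of sets $Y$. Then $\mathrm{St}\,T$ inverts $[Y/G]\to Y/G$.*

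*Proof.* List representatives $H_1,\dots,H_s$ of the conjugacy classes of subgroups, in order of non-increasing size. Let $Y_i$ be the union of the fixed subsheaves of all conjugates of $H_1,\dots,H_i$. Thus $Y_0=\emptyset$ and $Y_s=Y$.

Fix $i$. Put $G'=N_G(H_i)$, $W=G'/H_i$, $A=Y^{H_i}$ and $B=A\cap Y_{i-1}$. There is a map from the first of the following squares to the second:
$$\begin{array}{ccc}[B/G']&\to&[A/G']\\ \downarrow&&\downarrow\\ {[Y_{i-1}/G]}&\to&[Y_i/G]\end{array}\qquad\qquad\begin{array}{ccc}[B/W]&\to&[A/W]\\ \downarrow&&\downarrow\\ Y_{i-1}/G&\to&Y_i/G.\end{array}$$

We claim that both are pushouts of Nisnevich sheaves of spaces. Restrict to finite étale $\mathcal O^h$-schemes, obtaining stacks on the site of finite $\Gamma$-sets. There every full substack has a complement, and sections over $\mathcal O^h$ commute with disjoint unions. The horizontal maps are inclusions of full substacks. So it suffices to show that in each square the two complements are equivalent, and this can be checked on the strict stalk.

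On that stalk, $Y_i\setminus Y_{i-1}$ consists of the points whose stabilizer is conjugate to $H_i$. It equals $G\times_{G'}(A\setminus B)$, and $W$ acts freely on $A\setminus B$. This proves the claim.

By Lemma 2.3, $\mathrm{St}\,T$ inverts the maps between the top corners. The result follows by induction on $i$. ∎

Let $\mathcal Q$ be the class of coproducts of stacks $[Y/G]$ as in Lemma 2.4. It contains all étale sheaves of sets. It is closed under products, and under $\mathcal X\mapsto[\mathcal X^d/\Sigma_d]$ by passage to wreath products. By (2.1) it is closed under $T$.

**Proposition 2.5.** *If the underlying presheaf of $M\in\mathcal M$ lies in $\mathcal Q$, then $\mathrm{St}\,M\simeq\mathrm{St}\,\pi M$. In particular, naturally in $Y$,*
$$\mathrm{St}\,T[Y/G]\simeq L\Lambda[Y/G].$$
*For the stack $\mathrm{FEt}=T(\operatorname{Spec}k)$ of finite étale schemes, which is the zeroth normed power, we get $L(\mathrm{FEt}^{gp})_{(p)}\simeq\Lambda$.*

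*Proof.* Both $T^qM$ and $T^q\pi M$ lie in $\mathcal Q$, and both have sheaf of components $N^q\pi M$. By Lemma 2.4, $\mathrm{St}$ inverts $T^{q+1}M\to T^{q+1}\pi M$. Taking the realization over $q$ gives the first claim.

The rest follows from Lemma 2.1. Indeed, for a discrete $\Gamma$-set $S$, the monoid $(NS)^\Gamma$ is free on the orbits, so its $p$-localized group completion is $\Lambda[S]^\Gamma$. ∎

### 2.3 The comparison

The semiring structure gives a natural map $\mathrm{Sym}^n_{\mathbb N}\pi M\to\pi D_n^\otimes M$, whose source is the symmetric power for the tensor product of commutative monoids. By (2.1) it is an isomorphism for representable $M$. Both sides preserve sifted colimits, so it is always an isomorphism. We obtain natural multiplicative maps
$$\psi_n:D_n^\otimes M\longrightarrow\pi D_n^\otimes M\longrightarrow\mathrm{Sym}^n\big((\pi M)^{gp}\otimes\Lambda\big).$$

**Proposition 2.6.** *Let $M$ be an étale sheaf of commutative monoids with free strict stalks. Then $\mathrm{St}$ inverts $\psi_n$ for all $n\ge0$.*

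*Proof.* By (2.1) and Proposition 2.5, $\mathrm{St}$ inverts $\psi_n$ for each $T^{q+1}M$. The functor $D_n^\otimes$ preserves realizations. It remains to show that
$$\big|\mathrm{Sym}^n\big((N^{\bullet+1}M)^{gp}\otimes\Lambda\big)\big|\to\mathrm{Sym}^n(M^{gp}\otimes\Lambda)$$
is a Nisnevich-local equivalence.

A strict stalk of $M$ has the form $NS$ for a $\Gamma$-set $S$. Applying $N$ to the inclusion $S\to NS$ gives the resolution $N^{\bullet+1}NS\to NS$ an extra degeneracy consisting of equivariant monoid maps. Now apply (S). ∎

Let $b:\mathbb P^1\to D$ be the pointed map induced by $\mathbb P^1\subset\mathbb P^\infty$. Put $\mathrm{Sym}^n=0$ for $n<0$.

**Corollary 2.7.** *For all $n\in\mathbb Z$, multiplication by $b$ gives an equivalence $L\,\mathrm{Sym}^nD\simeq\Omega_{\mathbb P^1}L\,\mathrm{Sym}^{n+1}D$. The resulting motivic spectrum is $H\Lambda$.*

*Proof.* The bundle $\mathcal O(1)$ defines a map of commutative monoids $\mathbb P^\infty\to\mathrm{Pic}=K(\mathbb Z(1),2)$, which is a motivic equivalence [MV, §4]. Both sides are étale stacks, so this is a map of normed monoids [BHo, Corollary C.16].

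Let $M$ be the telescope of the prime-to-$p$ power maps of $\mathbb P^\infty$. Its motivic localization is $K(\Lambda(1),2)$. By Lemma 1.1, Proposition 2.6 and passage to a filtered colimit, $\mathrm{St}\,D_n^\otimes M\simeq L\,\mathrm{Sym}^nD$.

For $n\ge1$, (BH1) identifies the motivic localization of $D_n^\otimes M$ with $\Omega^\infty$ of the connective $p$-local object $\Lambda(n)[2n]$. Hence $L\,\mathrm{Sym}^nD\simeq\Lambda(n)[2n]$, compatibly with products on underlying spaces. So the bonding maps on underlying spaces are those of $H\Lambda$. Their sources and targets are connective, so they are equivalences of $S^1$-spectra.

For $n=0$, the class $b$ generates $\Omega_{\mathbb P^1}\Lambda(1)[2]=\Lambda$. For $n<0$, use $\Omega_{\mathbb P^1}\Lambda=0$. ∎

## 3. Proof of Theorem A

### 3.1 The spectra $E_R$

Over $\mathbb F_p$ we have $\pi_{**}H\Lambda=\Lambda$, concentrated in bidegree $(0,0)$. This follows from results of Quillen and Geisser–Levine; see [BH, §2.2.1].

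Call a filtration $\cdots\to X_{j+1}\to X_j\to\cdots\to X$ in $SH(\mathbb F_p)$ *Tate* if:

1. $\omega^\infty\Sigma^{-2j,-j}(X/X_j)=0$ for all $j$;
2. $\lim_jX_j=0$;
3. $X_j/X_{j+1}$ lies in the localizing subcategory generated by $\Sigma^{2j,j}H\Lambda$.

**Lemma 3.1.** *For a Tate filtration, $\pi_{*,j}X\cong\pi_{*,j}(X_j/X_{j+1})$. If a map of Tate filtered spectra $X\to X'$ induces an isomorphism $\pi_{**}X\cong\pi_{**}X'$, then it is a filtered equivalence.*

*Proof.* By (3), the homotopy groups of $X_i/X_{i+1}$ are concentrated in weight $i$. By (2), it follows that $\pi_{*,j}X_{j+1}=0$. By (1), $\pi_{*,j}X=\pi_{*,j}X_j$. This gives the first claim.

A map as in the statement is therefore a $\pi_{**}$-isomorphism on graded pieces. These are cellular by (BH2), so it is an equivalence on graded pieces. By (2) it is an equivalence on each $X_j$. By (1) it is an equivalence on $X$, since the functors $\omega^\infty\Sigma^{-2j,-j}$ are jointly conservative. ∎

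Call a spectrum *even* if $\pi_{a,j}=0$ for $a\ne2j$. By (BH2), the slice filtration of $MGL_{(p)}$ is Tate. So $MGL_{(p)}$ is even, with homotopy $\mathbb L$.

The finite sums of the modules $\Sigma^{2j,j}MGL_{(p)}$ therefore have discrete mapping spectra. They form the symmetric monoidal category of finite free graded $\mathbb L$-modules. Hence the cellular $MGL_{(p)}$-modules form the symmetric monoidal derived category of graded $\mathbb L$-modules.

**Define $E_R$** to be the commutative algebra corresponding to $R$. Over a general field, define it by pullback.

The module $E_R$ is the realization of a simplicial object whose terms are sums of modules $\Sigma^{2i,i}MGL_{(p)}$. Since $f_j$ preserves colimits, (BH2) shows that $f_jE_R$ is $j$-connective and that the slice filtration of $E_R$ is Tate.

**Lemma 3.2.** *Let $E$ be an even, $p$-local, oriented $E_\infty$-ring with coefficient ring $R$ and formal group law $F$. There is an orientation-preserving $E_\infty$-map $E_R\to E$ inducing an isomorphism on $\pi_{**}$. It is an equivalence if $E$ is cellular.*

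*Proof.* The orientation gives a homotopy ring map $MGL\to E$, and $E\otimes MGL^{\otimes r}$ is a sum of modules $\Sigma^{2i,i}E$ [NSØ, §6]. So the spaces $\mathrm{Map}(MGL^{\otimes r},E)$ are discrete.

Resolve $MGL$ by iterated free $E_\infty$-algebras. These are colimits of tensor powers of $MGL$, so $\mathrm{Map}_{\mathrm{CAlg}}(MGL,E)$ is the totalization of a cosimplicial set. It is thus the equalizer of
$$[MGL,E]\rightrightarrows\prod_r[MGL^{\otimes r},E]^{\Sigma_r},$$
which is the set of homotopy ring maps.

Hence $E$ is a commutative $MGL_{(p)}$-algebra. Cellularization of modules is lax symmetric monoidal and preserves $\pi_{**}$. The cellularization of $E$ is therefore $E_R$. ∎

### 3.2 The model

**Step 1: a filtered $\Omega$-spectrum.** Let $I_m\subset\mathcal A_m$ be the ideal generated by the $x_f$, with $I_m^j=\mathcal A_m$ for $j\le0$. On a strict stalk we have $\mathbb P^\infty=NS$ by Lemma 1.1, and so
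$$\mathcal A_m=R[x_s:s\in S]/(x)^m.$$
Indeed, $F$ makes the ideal $(x)$ on the right an abelian group, so $s\mapsto x_s$ extends uniquely to a homomorphism from $NS$.

Polynomial degree splits the $I_m$-adic filtration equivariantly, so (S) applies to it. For $j<m$, its $j$-th graded piece is $R\otimes\mathrm{Sym}^jD$.

Put $\mathcal E^n_j=\lim_mL(I_m^j)^n$, where the outer superscript denotes the part of degree $n$. Put $\mathcal E^n=\mathcal E^n_0$. Then
$$\mathcal E^n/\mathcal E^n_m=L\mathcal A_m^n,\qquad\lim_j\mathcal E_j^n=0,\qquad\mathcal E^n_j/\mathcal E^n_{j+1}=L(R^{n-j}\otimes\mathrm{Sym}^jD).\tag{3.1}$$

The strict stalks of $\mathrm{Sym}^jD$ are permutation modules $\Lambda[S']$. For every $\Lambda$-module $C$ we have $(C\otimes\Lambda[S'])^\Gamma\cong C\otimes\Lambda[S'/\Gamma]$. So a free resolution of $R^{n-j}$ stays Nisnevich exact after tensoring with $\mathrm{Sym}^jD$. The last term of (3.1) is therefore $R^{n-j}\otimes^{\mathbf L}_\Lambda L\,\mathrm{Sym}^jD$, which is $j$-connective by Corollary 2.7.

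The assignment $f\mapsto x_f$ defines a pointed map $x:\mathbb P^\infty\to\mathcal E^1_1$. Its restriction to $\mathbb P^1$ lifts $b$, and we denote it by $b$ as well. Multiplication by $b$ gives maps
$$\mathcal E_j^n\to\Omega_{\mathbb P^1}\mathcal E_{j+1}^{n+1}.$$
They are equivalences on graded pieces by Corollary 2.7. By completeness they are equivalences.

Thus $(\mathcal E^n)_n$ is an $\Omega$-spectrum $E$, filtered by the $\Omega$-spectra $E_j=(\mathcal E^n_{n+j})_n$. This filtration is Tate. Condition (1) holds because $\mathcal E_0^{-j}=\mathcal E^{-j}$. Conditions (2) and (3) follow from (3.1) and Corollary 2.7. By Lemma 3.1, $E$ is even and the structure map $R^{-j}\to\pi_{2j,j}E$ is an isomorphism.

**Step 2: ring structure and orientation.** The object $\mathcal E^\bullet$ is a graded $E_\infty$-algebra over $R$. Invert $b$ in the graded $E_\infty$-ring $\sigma^\infty\mathcal E^\bullet$. This localization is computed by the telescope [BHo, §12.1], whose part of degree $n$ is
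$$\operatorname*{colim}_r\Sigma^{-2r,-r}\sigma^\infty\mathcal E^{n+r}=\Sigma^{2n,n}E.$$
So $E$ is an $E_\infty$-ring, and the equivalences $\mathcal E^n\simeq\omega^\infty\Sigma^{2n,n}E$ form a map of graded $E_\infty$-rings.

The class $x\in E^{2,1}(\mathbb P^\infty)$ restricts on $\mathbb P^1$ to the suspension of $1$. It is therefore an orientation.

The multiplication $\mu$ of $\mathbb P^\infty$ classifies the tensor product of line bundles. By the definition of $\mathcal A_m$,
$$\mu^*x=F(\mathrm{pr}_1^*x,\mathrm{pr}_2^*x)\quad\text{in }\pi_0L\mathcal A_m^1(\mathbb P^d\times\mathbb P^d).$$
For $m\gg d$ this group is $E^{2,1}(\mathbb P^d\times\mathbb P^d)$. This follows from the connectivity of the graded pieces in (3.1) and the bound $2d$ on Nisnevich cohomological dimension. Hence the formal group law of $E$ is $F$.

**Step 3: identification.** Lemma 3.2 gives a $\pi_{**}$-isomorphism of $E_\infty$-rings $E_R\to E$. By condition (1), it lifts to a filtered map
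$$f_jE_R\to f_jE\xleftarrow{\ \simeq\ }f_j(E_j)\to E_j.$$
By Lemma 3.1, $E_R\simeq E$ and $f_jE_R\simeq E_j$. Theorem A now follows from (3.1). ∎

## 4. Proof of Theorem B

For a pointed sheaf $Y$, put $\tilde\Lambda[Y]=\Lambda[Y]/\Lambda[*]$.

**Lemma 4.1.** *For every subgroup $G\subset\Sigma_r$, the object $L\tilde\Lambda[(\mathbb P^\infty)^{\wedge r}/G]$ is $r$-connective.*

*Proof.* Put $\Phi(Y)=\tilde\Lambda[Y^{\wedge r}/G]$. It suffices to treat $\Phi(\mathbb P^d)$ for each $d$. Let $\mathbb A^d\subset\mathbb P^d$ consist of the polynomials with invertible constant term, and let $H$ be the complementary hyperplane.

The simplicial mapping cone $C_\bullet$ of this inclusion has $C_q=\mathbb P^d\vee(\mathbb A^d)^{\vee q}$. The contraction $f(t)\mapsto f(st)$ makes each $\mathbb P^d\to C_q$ a pointed $\mathbb A^1$-homotopy equivalence. The functor $\Phi$ preserves such homotopies, since a homotopy amounts to a natural family of maps on $U$-sections indexed by $s\in\mathcal O(U)$. So $L\Phi(\mathbb P^d)\simeq L|\Phi(C_\bullet)|$.

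On strict stalks, $\mathbb A^d$ is an equivariant wedge summand of $\mathbb P^d$. So (S) applies to $C_\bullet\to\mathbb P^d/\mathbb A^d$, and we get $L\Phi(\mathbb P^d)\simeq L\Phi(\mathbb P^d/\mathbb A^d)$.

Put $X=(\mathbb P^d)^r$ and $X'=X\setminus H^r$. Then $\Phi(\mathbb P^d/\mathbb A^d)=\Lambda[X/G]/\Lambda[X'/G]$. By (S) and Proposition 2.5, its localization is the cofiber of
$$\mathrm{St}\,T[X'/G]\to\mathrm{St}\,T[X/G].$$

The space $[X/G]/[X'/G]$ is the colimit, over $U\to B_{\acute et}G$, of the twisted forms $X_U/X'_U$. By homotopy purity [MV, §3], each is the Thom space of a vector bundle of rank $r$. Each is therefore a colimit of spaces $S^{2r,r}\wedge V_+$, which are $r$-fold suspensions. The functor $\mathrm{St}\,T$ preserves colimits, inverts motivic equivalences and takes connective values. The claim follows. ∎

**Lemma 4.2.** *The object $LJ^m$ is $m$-connective.*

*Proof.* For a commutative monoid $M$, let $J(M)\subset\Lambda[M]$ be the augmentation ideal. Let $N_*$ be the free commutative monoid functor on pointed sets, with the base point as unit.

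As in Proposition 2.6, the resolution $N_*^{\bullet+1}\mathbb P^\infty\to\mathbb P^\infty$ is split on strict stalks by equivariant monoid maps. By (S), it suffices to show that each $LJ^m(N_*^{q+1}\mathbb P^\infty)$ is $m$-connective. Using the variables $[z]-1$ gives, naturally in the pointed set $Z$,
$$J^m(N_*Z)=\bigoplus_{j\ge m}\tilde\Lambda[Z^{\wedge j}/\Sigma_j].$$

Take $Z=N_*^qY$. A non-base element of $Z^{\wedge j}/\Sigma_j$ is a nested system of nonempty multisets, with $r\ge j$ entries from $Y\setminus\{*\}$ in total. Pointed maps do not increase $r$, so $r$ defines a natural exhaustive filtration. Its $r$-th subquotient is a finite wedge of sets $Y^{\wedge r}/G$. There is one for each shape of nesting, and $G\subset\Sigma_r$ is the symmetry group of that shape.

After applying $\tilde\Lambda$, this filtration splits equivariantly on strict stalks. Now take $Y=\mathbb P^\infty$ and use (S) and Lemma 4.1. ∎

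*Proof of Theorem B.* The spectrum $KGL_{(p)}$ is a cellular oriented $E_\infty$-ring [DI, GS]. By Quillen's computation of $K_*(\mathbb F_p)$, it is even with coefficient ring $R=\Lambda[\beta^{\pm1}]$. Its formal group law is $x+y-\beta xy$. By Lemma 3.2 it is $E_R$.

The assignment $[f]\mapsto1-\beta x_f$ identifies $\Lambda[\mathbb P^\infty]/J^m$ with $\mathcal A_m^0$. By (S) we obtain cofiber sequences
$$LJ^m\to L\Lambda[\mathbb P^\infty]\to L\mathcal A_m^0.$$
Lemma 4.2 gives $\lim_mLJ^m=0$. Hence
$$L\Lambda[\mathbb P^\infty]\simeq\lim_mL\mathcal A_m^0\simeq\omega^\infty KGL_{(p)}=K_{(p)},$$
and these are $E_\infty$-maps by §3.2. The statement about $LJ^m$ follows from the first equivalence of Theorem A. ∎

## 5. Proof of Theorem C

For part (1), $k$ is any field. Röndigs and Østvær prove the comparison on dualizable objects. We reach all objects by letting a point of $\mathbb P^N$ vary, in the spirit of Segal's scanning map [Se].

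For a smooth $k$-scheme $S$, consider the adjunction $\varphi^*:SH(S)\rightleftarrows DM(S):\varphi_*$ of stable $\infty$-categories, with integral coefficients. We use three standard facts.

- **(D1)** The functor $\varphi^*$ is symmetric monoidal. It commutes with $g^*$ and, for smooth $g$, with $g_\sharp$. Hence $\varphi_*$ commutes with smooth pullback. Moreover $\varphi_*$ is conservative, preserves colimits, and sends the unit to $H\mathbb Z$ [CD1, §§11.1–11.2].
- **(D2)** For $X$ smooth over $S$, the spectrum $\varphi_*\varphi^*\Sigma^\infty X_+$ is associated with the prespectrum of sheaves $\mathbb Z_{tr,S}(X_+\wedge(\mathbb P^1)^{\wedge r})$. This holds because forgetting transfers preserves stable equivalences ([CD1, 6.3.9], [CD2, §2.2]).
- **(D3)** Let $q:P\to\operatorname{Spec}k$ be smooth and projective, and let $I\in SH(P)$ be the Thom spectrum of the negative of the tangent bundle. Then $q_*\simeq q_\sharp(I\otimes-)$ on $SH(P)$, and $q_\sharp I$ is dualizable [CD1, §2.4].

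For $Y\in SH(S)$ and $A\in DM(S)$, let
$$\theta(Y,A):Y\otimes\varphi_*A\to\varphi_*(\varphi^*Y\otimes A)$$
be adjoint to $\mathrm{id}\otimes\text{counit}$. It is an equivalence when $Y$ is dualizable, as for any symmetric monoidal left adjoint. Let $C_S(Y)$ be the cofiber of $\theta(Y,\mathbf 1)$. We show that $C_k=0$.

Let $P=\mathbb P^N_k$, and let $j:U\to P$ be an open immersion.

**Step 1: $C_P(j_\sharp\mathbf 1)=0$.** This observation is due to Cisinski and Déglise [CD1, §6.3]; we recall the argument.

Let $V$ be a connected smooth $P$-scheme. A finite $P$-correspondence from $V$ to $U\times(\mathbb P^1)^r$ is a combination of subvarieties of $V\times_P(U\times(\mathbb P^1)^r)$ that are finite and surjective over $V$. There are no such subvarieties unless $V\to P$ factors through $U$.

On presheaves, $j_\sharp$ is extension by zero. So for $X=U$, every sheaf in (D2) lies in the image of $j_\sharp$. Hence the target of $\theta(j_\sharp\mathbf 1,\mathbf 1)$ lies in $j_\sharp SH(U)$. The source does too, by the projection formula.

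The functor $j^*$ is conservative on $j_\sharp SH(U)$, and it sends this map to the equivalence $\theta(\mathbf 1,\mathbf 1)$. This proves Step 1.

**Step 2: an assembly map.** Let $\mathrm{Ex}:q_\sharp\varphi_*\to\varphi_*q_\sharp$ be the exchange transformation. For $Y\in SH(P)$ and $A\in DM(k)$, the projection formulas for $q_\sharp$ give a natural identification
$$\mathrm{Ex}\circ q_\sharp\theta(Y,q^*A)\simeq\theta(q_\sharp Y,A).\tag{5.1}$$
Indeed, both sides are adjoint to $\mathrm{id}\otimes\text{counit}$.

Taking $A=\mathbf 1$ and passing to cofibers gives a natural map
$$\alpha_Y:q_\sharp C_P(Y)\to C_k(q_\sharp Y).$$
It is an equivalence whenever $\mathrm{Ex}$ is an equivalence at $\varphi^*Y$.

Now take $Y=I$ and $A=\varphi^*Z$ in (5.1), for any $Z\in SH(k)$. Both maps $\theta$ are equivalences, because $I$ and $q_\sharp I$ are dualizable. So $\mathrm{Ex}$ is an equivalence at $\varphi^*(I\otimes q^*Z)$. Hence $\alpha_{I\otimes q^*Z}$ is an equivalence.

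**Step 3: $C_k(\Sigma^\infty U_+)=0$.** Put $Y=j_\sharp\mathbf 1$, so that $q_\sharp Y=\Sigma^\infty U_+$, and put $Z=q_*(I^{-1}\otimes Y)$. Tensoring the counit $q^*Z\to I^{-1}\otimes Y$ with $I$ gives a map $e:I\otimes q^*Z\to Y$.

By (D3), $q_\sharp e$ is $q_*$ applied to that counit. It therefore has a section, by the triangle identity. Consider the commutative square
$$\begin{array}{ccc}q_\sharp C_P(I\otimes q^*Z)&\longrightarrow&q_\sharp C_P(Y)\\ \downarrow&&\downarrow\\ C_k\big(q_\sharp(I\otimes q^*Z)\big)&\longrightarrow&C_k(q_\sharp Y).\end{array}$$
The left map is an equivalence by Step 2, and the upper right corner is zero by Step 1. So the bottom map is zero. It also has a section, so its target is zero.

**Step 4: conclusion.** Let $X$ be a smooth closed subscheme of an open subset $U\subset\mathbb P^N$, with trivial normal bundle of rank $c$. Homotopy purity gives $U/(U\setminus X)\simeq\Sigma^{2c,c}X_+$. The functor $C_k$ preserves colimits and commutes with Tate twists. So Step 3 gives $C_k(\Sigma^\infty X_+)=0$.

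This class of schemes $X$ is closed under passage to open subsets, and every smooth scheme is covered by its members. So their twists and shifts generate $SH(k)$ under colimits, and $C_k=0$.

The functor $\mathrm{Mod}_{H\mathbb Z}\to DM(k)$ has a right adjoint that is conservative and preserves colimits. On a free module $Y\otimes H\mathbb Z$, the unit of the adjunction is $\theta(Y,\mathbf 1)$, which is an equivalence. Free modules generate, so the adjunction is an equivalence. This proves (1).

For (2), let $k$ have characteristic $p$. By (1), $\varphi_*(M(X)\otimes\Lambda)\simeq X_+\wedge H\Lambda$. By Corollary 2.7, pulled back to $k$, this spectrum is associated with the prespectrum $\big(L(X_+\wedge\mathrm{Sym}^rD)\big)_r$. Applying $\omega^\infty\Sigma^{2n,n}$ gives the stated colimit. ∎
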